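\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\alg}{{\rm alg}}
\newcommand{\tor}{{\rm tor}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\Sol}{{\rm Sol}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\begin{document}

\title[Manin-Mumford for commutative algebraic groups]{A Manin-Mumford
theorem for endomorphisms of commutative algebraic groups in positive
characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Manin-Mumford theorem for the preperiodic points of an
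endomorphism of an arbitrary commutative algebraic group in positive
characteristic, assuming only that the equations of preperiodicity have
finitely many solutions. It covers semiabelian varieties, groups of Witt
vectors, and Anderson $t$-modules of any characteristic, which need not be
pure, uniformizable or abelian.
\end{abstract}

\maketitle

\section{Introduction}

Two analogues of the Manin-Mumford conjecture have long been known in
characteristic $p$. By theorems of Scanlon~\cite{ScMM} and of Pink and
Roessler~\cite{PR}, a subvariety of a semiabelian variety with dense torsion
is built from cosets and varieties over finite fields. By another theorem of
Scanlon~\cite{ScDr}, conjectured by Denis~\cite{De}, a subvariety with dense
torsion of a power of a Drinfeld module of generic characteristic is a finite
union of cosets. In both cases the torsion points are the preperiodic points
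of an endomorphism of a commutative algebraic group. Here we treat all such
groups and endomorphisms together. Two features of the classical cases are
lost in this generality: the groups may be far from semisimple, and a group
defined over a finite field may have continuous families of subgroups.

For $t$-modules the problem was studied by Demangos~\cite{Dem}. Binyamini,
Novikov and Saettone~\cite{BNS} treated products of two Drinfeld modules of
equal rank by the Pila-Zannier method, and that method was extended
in~\cite{MMA} to pure uniformizable abelian Anderson modules.

Our proof is algebraic, and several of its ideas are borrowed. Capturing the
torsion by difference equations, with the help of two places, is Hrushovski's
method~\cite{HrMM}, used also in~\cite{ScMM, ScDr}. Splitting an invariant
germ according to slopes follows Pink and Roessler~\cite{PR}, and the lattice
argument for the slopes is adapted from Zink~\cite{Zi}. The use of Gauss maps
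follows Pillay and Ziegler~\cite{PZ}. Lemma~\ref{split} plays the role which
the dichotomy theorem for difference fields plays in~\cite{ScMM}, and it is
close to the canonical base property proved by Chatzidakis~\cite{Ch}. The
families of subgroups are controlled by a lifting argument in
Section~\ref{goodred}.

\section{Statement of the main theorem}

Let $K$ be an algebraically closed field of characteristic $p$ and let
$k := \FF_p^\alg \subseteq K$. Algebraic groups and their algebraic subgroups
are taken to be commutative, smooth and connected. We write $\cA$ for the
category of such groups over $K$ with all isogenies inverted. It is abelian,
and its objects have finite length~\cite{Br}. A morphism $W \to W'$ of $\cA$
is given by its graph, a subgroup of $W \times W'$ whose projection to $W$ is
an isogeny.

\begin{Def}
Let $\phi$ be an endomorphism of an algebraic group $G$ over $K$. Its group
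of \emph{preperiodic points} is
$$T := \{ x \in G(K) : \phi^m(x) = \phi^n(x) \text{ for some } m > n \geq 0 \}.$$
\begin{itemize}
\item $\phi$ is \emph{nondegenerate} if $\phi^m - \phi^n$ is an isogeny for
all $m > n \geq 0$.
\item $\phi$ has \emph{good reduction} if $(G,\phi)$ has a model over a
finitely generated subring of $K$ all of whose closed fibres are
nondegenerate.
\item An \emph{isotrivial subquotient} is a nonzero quotient $G'/G''$ of
$\phi$-stable subgroups such that $(G'/G'',\phi)$ is isomorphic in $\cA$ to a
group with an $\cA$-endomorphism, both defined over $k$.
\end{itemize}
\end{Def}

The next definition is modelled on Hrushovski's in~\cite{HrML}.

\begin{Def}
An irreducible subvariety $X \subseteq G$ is \emph{quasi-special} if there
are
\begin{itemize}
\item an algebraic group $H_0$ and a subvariety $X_0 \subseteq H_0$, both
defined over $k$,
\item a subgroup $H \leq G \times H_0$, projecting onto $H_0$, in which the
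points of $T \times H_0(k)$ are Zariski dense,
\item a component $X'$ of $H \cap (G \times X_0)$, and a point $a \in T$
\end{itemize}
such that $X$ is the closure of $a + {\rm pr}_G(X')$. It is \emph{special}
if in addition ${\rm pr}_G : H \to G$ has finite kernel.
\end{Def}

Thus, up to isogeny and translation, a special variety is a component of the
preimage of a variety over $k$ under a homomorphism from a subgroup of $G$.

\begin{thm}
\label{main}
Let $\phi$ be a nondegenerate endomorphism of a commutative algebraic group
$G$ over $K$, and let $X \subseteq G$ be an irreducible closed subvariety.
\begin{enumerate}
\item If $X \cap T$ is Zariski dense in $X$, then $X$ is quasi-special.
\item If $X \cap T$ is Zariski dense in $X$ and $(G,\phi)$ has no isotrivial
subquotient, then $X$ is a translate of an algebraic subgroup by a point
of~$T$.
\item If $\phi$ has good reduction, then $X \cap T$ is Zariski dense in $X$
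if and only if $X$ is special.
\end{enumerate}
\end{thm}

\begin{cor}
\label{tmod}
Suppose that no eigenvalue of $d\phi$ on ${\rm Lie}(G)$ lies in $k$. Then the
Zariski closure of any subset of $T$ is a finite union of translates of
algebraic subgroups by points of $T$. In particular, this holds for the
torsion of every $t$-module of generic characteristic.
\end{cor}

Nondegeneracy is no restriction when $G$ is unipotent. Indeed, one may divide
by the largest subgroup killed by some $\phi^m - \phi^n$, and $T$ is the full
preimage of the preperiodic points of the quotient.

A nondegenerate $\phi$ has good reduction if $G$ is semiabelian, if $d\phi$
is nilpotent, or if $\phi$ is the action of $t$ on an abelian $t$-module of
any characteristic. In the last case this is because finite generation of the
$t$-motive over $K[t]$ spreads out. For $G$ semiabelian and $\phi = [2]$,
part (3) recovers the theorem of~\cite{ScMM, PR}. The subgroups in the
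theorem need not be preperiodic under $\phi$, as the diagonal for
$\psi \times \psi^2$ shows, and we make no assertion about the operators
which preserve them.

The ``if'' in (3) fails without good reduction. Let $\theta \in K \setminus k$
and let $\phi(x,y) := (\theta x + y, y^p)$ on $\Ga^2$. Then $T$ consists of the
points $(-\sum_{i \geq 0} y^{p^i} \theta^{-i-1}, y)$ with $y \in k$. The first
coordinates are rational functions of $\theta$ of unbounded degree, so $T$ is
dense. The line $y = 0$ is therefore special, but it meets $T$ only at the
origin. We do not know whether ``quasi-special'' can always be improved to
``special'' in~(1).

\section{The proof}

For large $n$ the group $A := p^n G$ is semiabelian, the reduced identity
component $U$ of $\ker p^n$ is unipotent, and $A \times U \to G$ is a
$\phi$-equivariant isogeny. The theorem is insensitive to such isogenies, so
we assume $G = A \times U$. The groups $p^i U / p^{i+1} U$ are isomorphic to
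powers of $\Ga$. We call them the \emph{layers} of~$U$.

Let $K_0$ be a finitely generated field over which all these data are
defined. Since $T \subseteq G(K_0^\alg)$, a variety in which the points of $T$
(or of $T \times H_0(k)$) are dense is defined over $K_0^\alg$. We therefore
assume $K = K_0^\alg$.

\subsection{Difference equations for the preperiodic points}

By a \emph{place} we mean a pair $v = (\cO,\rho)$, where $\cO$ is a valuation
ring of $K$ with residue field $k$, and $\rho \in {\rm Aut}(K/K_0)$ preserves
$\cO$ and acts on $k$ as $x \mapsto x^q$ for some power $q > 1$ of $p$. Every
finite subset of $K$ lies in the ring of some place. To see this, take a
smooth closed point of a large finitely generated subring, a valuation centred
there with the same residue field, an extension of it to $K$, and a Frobenius
element. We say that \emph{almost all} places have a property if all places
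whose ring contains a suitable finite set have it. Finitely many groups and
homomorphisms spread out over $\cO$ for almost all $v$. A bar denotes
reduction.

We shall use the following consequence of flatness, $\cO$ being henselian
with algebraically closed fraction field.
\begin{itemize}
\item[(L)] If a homomorphism of smooth $\cO$-group schemes is surjective on
the special fibre and $b$ is an $\cO$-point of the target, then every
$k$-point over $\bar{b}$ lifts to an $\cO$-point over $b$.
\end{itemize}

\begin{lem}
\label{pencil}
Let $\pi_0, \pi_1$ be endomorphisms of $\Ga^n$ with $\pi_0$ an isogeny. For
$a = \sum a_j t^j \in \FF_p[t]$, let $Z_a$ be the group of sequences
$(z_i)_{i \geq 0}$ in $\Ga^n$ satisfying
$$\pi_1 z_i = \pi_0 z_{i+1}, \qquad \sum_j a_j z_{i+j} = 0 \qquad (i \geq 0).$$
For almost all $v$ the following holds. For all but finitely many irreducible
$a$ we have $Z_a(K) = Z_a(\cO)$, and $Z_a(\cO) \to Z_a(k)$ is bijective.
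\end{lem}

\begin{proof}
Let $\tau$ be the $p$-power map, and let it commute with $t$. The twisted
Laurent polynomial ring $K(t)\{\tau^{\pm 1}\}$ is left and right Euclidean.
The matrix $\pi_1 - t \pi_0$ is nonsingular over it: after clearing
denominators, the top coefficient in $t$ of a left null vector would be a left
null vector of $\pi_0$. So invertible row and column operations bring it to
diagonal form with nonzero entries $f_1, \ldots, f_n$.

Choose a finitely generated ring $R$ and a monic $c \in R[t]$ such that
$R[t,1/c]$ contains all coefficients of the $f_j$, of the transforming
matrices and of their inverses, as well as the inverses of the two extreme
coefficients of each $f_j$. Suppose that $R \subseteq \cO$ and that $a$ is
prime to $\bar{c}$. Then $c$ and its Frobenius twists are units in
$\cO_a := \cO[t]/(a)$. Hence the cokernel $M$ of $\pi_1 - t\pi_0$ on row
vectors over $\cO_a\{\tau^{\pm 1}\}$ is a finite free $\cO$-module on which
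$\tau$ acts bijectively.

For a perfect $\cO$-algebra $B$ we have
$Z_a(B) = {\rm Hom}_{\cO\{\tau^{\pm 1}\}}(M,B)$. In a basis of $M$ this is the
set of solutions of a system $w^{(p)} = Cw$ with $C$ invertible over $\cO$.
Such a system is finite \'{e}tale over $\cO$.
\end{proof}

For irreducible $a \in \FF_p[t]$, lifted to $\ZZ[t]$, let $U[a^\infty]$ be the
group of points killed by a power of $a(\phi)$. Each $a(\phi)$ is an isogeny
of $U$, since $a$ divides some $t^m - t^n$ modulo $p$. We have
$$T = A_\tor \oplus \bigoplus_a U[a^\infty].$$
Call $a$ \emph{good} at $v$ if on every layer $a(\phi)$ has the same number of
zeros over $k$ as over $K$. Let $T_v$ be the sum of $A_\tor$ and the
$U[a^\infty]$ with $a$ good at $v$.

The commutative ring $\cR := \ZZ \times \ZZ[\phi]$ acts on $A \times U$. Call
$P \in \cR[s]$ \emph{admissible} if its degree is positive, and its leading
coefficient, its constant coefficient and its resultants with all $s^n - 1$
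are isogenies of $G$. A periodic sequence satisfying the linear recurrence
defined by $P$ is killed by one of these resultants. So there are only
finitely many such sequences of each period, and their terms lie in $T$.

\begin{lem}
\label{equations}
A given $a$ is good at almost all places. For almost all $v = (\cO,\rho)$, all
but finitely many $a$ are good, reduction gives a bijection
$U[a^\infty] \to \overline{U}[a^\infty]$ for every good $a$, and
$P(\rho) T_v = 0$ for some admissible $P$.
\end{lem}

\begin{proof}
The first claim holds by spreading out. The second is Lemma~\ref{pencil} with
$\pi_0 = 1$ and $\pi_1 = \phi$. If $a$ is good, then $a(\phi)^j$ has equally
many zeros on $U$ and on $\overline{U}$, and the latter all lift by (L). This
gives the third claim. In the same way reduction is a bijection
$A_\tor \to \overline{A}(k)$ once $\overline{A}$ has the same toric rank and
$p$-rank as $A$, as in~\cite{ScMM}.

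It remains to find an admissible $P$ such that $P(\Fr_q)$ kills the reduction
of $T_v$. The endomorphism ring $M_n(\FF_q\{\tau\})$ of the reduction of a
layer is finite over its central subring $\FF_p[\Fr_q]$. So
$Q(\phi,\Fr_q) = 0$ on that layer for some nonzero $Q \in \FF_p[t,s]$.
Irreducible factors of $Q$ in $s$ alone define isogenies and may be cancelled.
Those in $t$ alone act surjectively on the sum of the good primary components.
Hence that sum is killed by a polynomial all of whose irreducible factors
involve both variables.

Multiply these polynomials over all layers and lift the product to
$P_U \in \ZZ[t,s]$, keeping its degree in $s$. The extreme coefficients of
$P_U$ and its resultants with the $s^n - 1$ are nonzero modulo $p$, so they
define isogenies of $U$. Let $P_A \in \ZZ[s]$ be the characteristic polynomial
of Frobenius on $\overline{A}$, whose roots have absolute value greater than
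one. Equalize the degrees by multiplying $P_A$ by a power of $s - 2$ and $P_U$
by a power of $s - t$. Then $P := (P_A,P_U)$ is as required.
\end{proof}

\subsection{Subvarieties with periodic germs}

Let $Y$ be an irreducible subvariety of an algebraic group $W$. For a smooth
point $y$ of $Y$, the \emph{germ} $Y_y \subseteq \widehat{W}$ is the completion
of $Y - y$ at the origin. An isogeny induces an isomorphism between the
perfections of the completed local rings. So an automorphism of $W$ in $\cA$
acts on the reduced closed formal subschemes of $\widehat{W}$. We say that $Y$
is \emph{minimal} in $W$ if $Y - Y$ generates $W$ and the stabilizer of $Y$ is
finite.

\begin{lem}
\label{slopes}
Let $F$ be an automorphism of $W$ in $\cA$. After replacing $F$ by a power and
$W$ by an isogenous group, there is an $F$-stable decomposition
$\widehat{W} = \prod_{m \in \ZZ} \cG_m$ with the following properties. On
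$\cG_0$ the map $F$ is an automorphism of the formal group. For $m \neq 0$ the
group $\cG_m$ is defined over $\FF_{p^{|m|}}$, and $F$ raises its coordinates
to the power $p^m$.
\end{lem}

\begin{proof}
Let $g := \dim W$ and let $M$ be the covariant Cartier module of $\widehat{W}$
(see~\cite{Zi}). The operator $V$ is injective on $M$, and $M/VM$ has length
$g$. Call a submodule of $M[V^{-1}]$ lying between $V^j M$ and $V^{-j} M$, for
some $j$, a lattice. Lattices are Cartier modules of formal groups isogenous to
$\widehat{W}$, and $F$ permutes them. For $\psi = F^a V^{-b}$ with $a \geq 1$
the limit
$$e(\psi) := \lim_n \tfrac{1}{n} \max \{ j : \psi^n M \subseteq V^j M \}$$
exists by superadditivity and equals $a\,e(F) - b$. Choose $a$ and $b$ with
$|e(\psi)| < 1/(g+1)$.

Since $e(V\psi^{g+1}) > 0$, the sum $M' := \sum_{n \geq 0} (V\psi^{g+1})^n M$
is a lattice. Put $M'' := \sum_{i=0}^{g} \psi^i M'$. The $g+2$ lattices
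$\sum_{i=0}^{j} \psi^i M''$, for $0 \leq j \leq g+1$, lie between $M''$ and
$V^{-1} M''$. Two consecutive ones therefore agree, which gives a lattice $L$
with $\psi L \subseteq L$. The map $\psi$ is not nilpotent on $L/VL$, for
otherwise $e(\psi) \geq 1/g$.

Fitting's lemma, applied to each $L/V^n L$, gives $L = L' \oplus L''$ with
$\psi$ bijective on $L' \neq 0$ and topologically nilpotent on $L''$. If
$b = 0$, then $F^a$ is an automorphism of $L'$. If $b \neq 0$, then by Lang's
theorem the fixed points of the semilinear map $\psi$ define a model of $L'$
over $\FF_{p^{|b|}}$. On this model $F^a = V^b$, which is the $p^b$-power
Frobenius. Continue with $L''$ by induction, and group the factors by exponent.

Finally, the resulting lattice may be assumed to contain $M$. It then
corresponds to the quotient of $\widehat{W}$ by a finite subgroup scheme, and
we divide $W$ by that subgroup scheme.
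\end{proof}

For each $n$, intersecting $Y - y$ with the $n$-th infinitesimal neighbourhood
of the origin defines a morphism $\gamma_n$ from the smooth locus of $Y$ to a
Grassmannian, the \emph{Gauss map}. If $\gamma_n(y) = \gamma_n(y')$ for all
$n$, then $Y - y = Y - y'$. By noetherianity one large $n$ suffices for all
pairs $y, y'$ over all extension fields. Suppose that the stabilizer of $Y$ is
finite and that $0$ is a smooth point of $Y$. It follows that $\gamma_n$ is
injective on \emph{formal points} of $Y$ at $0$, by which we mean points
reducing to $0$ with values in a complete local domain.

\begin{lem}
\label{rigid}
Let $Y \subseteq W$ and $Y' \subseteq W'$ be minimal and smooth at the origin.
An isomorphism of formal groups $\alpha : \widehat{W} \to \widehat{W}'$ which
carries the germ of $Y$ at $0$ onto that of $Y'$ is induced by an isomorphism
in $\cA$.
\end{lem}

\begin{proof}
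Let $D \subseteq Y \times Y'$ be the Zariski closure of the graph of $\alpha$
on the germ. It is irreducible. The identity
$\gamma'_n(y') = \alpha \gamma_n(y)$ holds on that graph, and hence on $D$ near
the origin. If $(u,u')$ is a formal point of $D$, then
$\gamma'_n(u') = \gamma'_n(\alpha u)$, so $u' = \alpha u$.

Let $C$ be the subgroup generated by $D$, and choose $r$ such that the sum map
$D^r \to C$ is dominant. We have shown that the equations of the graph of
$\alpha$ vanish in the completed local ring of $D^r$ at $0$, which is reduced.
Let $R \subseteq S$ be the local rings of $C$ and $D^r$ at $0$. As $S$ is
torsion free over $R$ and $\widehat{R}$ is a domain flat over $R$, the ring
$S \otimes_R \widehat{R}$ is torsion free over $\widehat{R}$. So is its
completion $\widehat{S}$. Thus $\widehat{R} \to \widehat{S}$ is injective, and
$\widehat{C}$ lies in the graph of $\alpha$. Since $C$ projects onto $W$, the
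two are equal.
\end{proof}

\begin{lem}
\label{split}
Let $Y$ be minimal in $W$ and let $F$ be an automorphism of $W$ in $\cA$.
Suppose that $Y_y$ is periodic under $F$ for a Zariski dense set of smooth
points $y$. After replacing $F$ by a power, there is an $F$-stable
decomposition $W = W' \oplus W''$ in $\cA$ such that
\begin{itemize}
\item $F = 1$ on $W'$, and the image of $Y$ in $W'$ is minimal;
\item $(W'',F)$ is isomorphic to a pair defined over $k$, and $F^n - 1$ is
invertible on $W''$ for all $n \geq 1$.
\end{itemize}
\end{lem}

\begin{proof}
The hypotheses are invariant under isogeny. So we may assume that
Lemma~\ref{slopes} holds for $W$ and $F$, that $0$ is a smooth point of $Y$,
and that $F$ fixes the germ $\cY$ of $Y$ at $0$.

\emph{The germ is a product.} Fix $m$. Let $x$ be the coordinates on the
$\cG_j$ with $j < m$, and $y$ those on the $\cG_j$ with $j \geq m$. Let
$I \subseteq K[[x,y]]$ be the ideal of $\cY$ and put
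$J := \sqrt{I + (x)} \cap K[[y]]$. Consider the automorphism
$\chi(f) := (F^* f)^{p^{-m}}$ of the perfection of $K[[x,y]]$. It preserves the
radical ideals generated by $I$ and by $x$, and it maps $K[[y]]$ into itself.
So $\chi(J) \subseteq J$.

There is therefore an $r$ such that $\chi^n(f)^{p^r} \in I + (x)$ for all
$f \in J$ and all $n \geq 0$. Applying $\chi^{-n}$, we see that in the
perfection of the regular ring $K[[x,y]]/I$ the element $f^{p^r}$ lies in the
ideal generated by $\chi^{-n}(x)$. The order of $\chi^{-n}(x)$ is at least
$p^n$, so $f \in I$. Thus the projection $(x,y) \mapsto (0,y)$ maps $\cY$ into
itself. Using $F^{-1}$ in place of $F$, so does $(x,y) \mapsto (x,0)$.

The two images are retracts of $\cY$, and hence smooth. Their product contains
$\cY$ and has the same tangent space, so it equals $\cY$. Varying $m$, we get
$\cY = \prod \cY_m$ with $\cY_m \subseteq \cG_m$. For $m \neq 0$ the factor
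$\cY_m$ is stable under a power of Frobenius, so it is defined over a finite
field. Write $\widehat{W} = \cG' \times \cG''$ and $\cY = \cY' \times \cY''$,
where $\cG' = \cG_0$ and $\cG''$ is the product of the other factors.

\emph{The product is algebraic.} Apply Lemma~\ref{rigid} to
$Y \times Y \subseteq W \times W$ and to the automorphism exchanging the two
copies of $\cG''$. One matrix entry of this automorphism is the projector onto
$\cG''$, which thus comes from $\cA$. So $\cG'$ and $\cG''$ are the formal
groups of $F$-stable subgroups $W'$ and $W''$. Replace $W$ by its \'{e}tale
cover $W' \times W''$, and $Y$ by the Zariski closure of $\cY$ there. Then
$Y = Y' \times Y''$, and both factors are minimal.

\emph{The first factor.} Let $\gamma_n$ be a Gauss map of $Y'$ with $n$ large.
The map $F$ acts on its target through a linear algebraic group. Replace $F$ by
a power lying in the identity component of the Zariski closure of the group it
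generates. Then $F$ fixes every point with finite orbit. Such points are dense
in the image of $\gamma_n$, so $F$ fixes that image pointwise. For a formal
point $u$ of $Y'$ we obtain $\gamma_n(Fu) = F\gamma_n(u) = \gamma_n(u)$, so
$Fu = u$. The graph of $F$ therefore contains the diagonal of $Y'$, and $F = 1$
on $W'$.

\emph{The second factor.} On each $\cG_m$ with $m \neq 0$ the map $F^n - 1$ is
invertible up to isogeny. So it is invertible on $W''$. Let $K^\dagger$ be a
copy of $K$ linearly disjoint from $K$ over $k$, inside a larger algebraically
closed field. The triple $(\cG'',\cY'',F)$ is defined over $k$. Hence
Lemma~\ref{rigid}, applied over the larger field, gives an isomorphism in the
isogeny category between $(W'',F)$ and its copy over $K^\dagger$.

The parameters defining that copy are generic over $K$ in a variety defined
over $k$. The existence of an isomorphism of given complexity is a
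$K$-constructible condition on these parameters. It therefore holds at some
$k$-point.
\end{proof}

\subsection{Finite rank quotients of $\sigma$-algebraic groups}

Let $K^*$ be a nonprincipal countable ultrapower of $K$, and write $k^*$ and
$T^*$ for the ultrapowers of $k$ and $T$. Since $K$ is countable, a subset
which is dense in an irreducible variety has a generic point of that variety
over $K$ in its ultrapower.

Morphisms of $\cA$ act on the groups $W(K^*)/W(K)$. Equations involving such
morphisms are read in these groups, and kernels of such morphisms are taken in
$\cA$. For $w \in W(K^*)$ let $H_w$ be the smallest subgroup of $W$ with
$w \in H_w(K^*) + W(K)$. Let $S_w \leq H_w$ be the identity component of the
stabilizer of the locus of $w$ over $K$. Put
$$\delta(w) := \dim H_w - \trdeg (w/K).$$
Thus $\delta(w) = 0$ if and only if the locus is a coset. Comparing the
dimensions of fibres gives the following.
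\begin{itemize}
\item[(D)] If $w' = u(w)$ for a morphism $u$ of $\cA$ defined on $H_w$, then
$H_{w'} = u(H_w)$ and $\delta(w') \leq \delta(w)$. Equality holds if and only
if $\ker u \leq S_w$. In that case $u$ induces an isomorphism
$H_w/S_w \cong H_{w'}/S_{w'}$.
\end{itemize}
We call such a $w'$ an \emph{image} of $w$. A \emph{constant} is a point of
$H_0(k^*)$ for some group $H_0$ defined over $k$. If $y$ is a constant, then
its locus and $H_y$ are defined over $k$.

\begin{Def}
A subgroup $T' \leq T$ is \emph{tame} if for every finite tuple $x$ from
$T'^*$ there is a constant $y$ with $\delta(x,y) = \delta(y)$.
\end{Def}

Lemmas~\ref{finiterank}, \ref{step}, \ref{modular} and~\ref{saturated} share
the following setting. We are given subgroups $T'' \leq T' \leq T$ stable under
${\rm Aut}(K/K_0)$, the automorphism $\sigma$ of some place, and an admissible
$P$ of degree $d$ such that
$$P(\sigma) T' \subseteq T'' \quad \text{and} \quad T'' \text{ is tame.}$$
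We fix a tuple $x \in (T'^*)^n$ and put $z := P(\sigma)x$. For a finite
interval $I \subseteq \ZZ$ we write $x_I := (\sigma^i x)_{i \in I}$, and
similarly $z_I$. Every object defined over $K$ is fixed by a power of $\sigma$,
and $\sigma$ acts on $k^*$ as a $q$-power map. The numbers $\dim H_{x_I}$ and
$\trdeg(x_I/K)$ depend only on $|I|$, and likewise for $z_I$.

\begin{lem}
\label{finiterank}
The number $\delta(x_I)$ is the same for all sufficiently long $I$.
\end{lem}

\begin{proof}
By (D) it is nondecreasing in $I$, so it is enough to bound it. The tuple
$z_{[0,m)}$ is an image of $x_{[0,m+d)}$ under a map whose kernel has dimension
at most $nd \dim G$. So it is enough to bound $\delta(z_I)$.

The numbers $\trdeg(\sigma^m z / K(z_{[0,m)}))$ are nonincreasing in $m$. Fix
$m$ at which they attain their minimum $r$. Then $\trdeg(z_I/K) \geq r|I|$ for
all $I$. Choose a constant $y$ with $\delta(z_{[0,m]},y) = \delta(y)$. By (D),
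$\delta(z_{[0,m)},y) = \delta(y)$ as well. Hence
$$\dim H_{(z_{[0,m]},y)} - \dim H_{(z_{[0,m)},y)}
= \trdeg(\sigma^m z / K(z_{[0,m)},y)) \leq r.$$
Apply $\sigma^j$. Since $\sigma^j y$ is the image of $y$ under a Frobenius
isogeny, the kernel of $H_{(z_{[j,j+m]},y)} \to H_{(z_{[j,j+m)},y)}$ has
dimension at most $r$ for every $j \geq 0$. It follows that
$\dim H_{z_I} \leq r|I| + O(1)$.
\end{proof}

Fix a long interval $I$ containing $[0,d)$. Put $W := H_{x_I}/S_{x_I}$, let
$u : H_{x_I} \to W$ be the quotient map, and let $w := u(x_I)$. The locus $Y$
of $w$ is minimal in $W$.

Let $\sigma^N$ fix $H_{x_I}$ and $S_{x_I}$, and let $I'$ be an interval
containing $I$ and $I + N$. By Lemma~\ref{finiterank} and (D), the projections
to $I$ and to $I + N$ both induce isomorphisms from $H_{x_{I'}}/S_{x_{I'}}$ to
$W$. Comparing them gives an automorphism $F$ of $W$ in $\cA$ with
$$\sigma^N w = Fw.$$
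Replacing $N$ by a multiple, we may assume that $\sigma^N$ fixes $F$. Further
multiples then replace $F$ by its powers. We shall pass to such multiples
without comment, so that $\sigma^N$ fixes any given object over $K$.

Let $\Sol_I \leq (G^n)^I$ be the identity component of the group of solutions
of the recurrence defined by $P$. In $\cA$ it is $\phi$-equivariantly
isomorphic to $G^{nd}$. The shift defines an automorphism $\Sigma$ of $\Sol_I$
in $\cA$ which commutes with $\phi$. By admissibility, $\Sigma^j - 1$ is
invertible for all $j \geq 1$.

The kernel of $H_{(x_I,z_J)} \to H_{z_J}$ decreases as the interval $J$ grows.
Let $D_I$ be its eventual value. It is a subgroup of both $H_{x_I}$ and
$\Sol_I$. The group $D_{I'}$ projects onto $D_I$ and onto $D_{I+N} = D_I$. So
$D_I$ is stable under $\Sigma^N$, and
\begin{equation}
\label{equiv}
u \circ \Sigma^N = F \circ u \quad \text{on } D_I.
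\end{equation}
If a morphism defined on $H_{x_I}$ kills $D_I$, then its value at $x_I$ is an
image of some $z_J$.

\begin{lem}
\label{step}
In $\cA$ the group $W$ is isomorphic to a group $H_0$ over $k$ in such a way
that $w$ becomes a constant and $F$ a power of Frobenius. In particular, $T'$
is tame.
\end{lem}

\begin{proof}
The locus of $(w,\sigma^N w)$ lies in a translate of the graph of $F$, and both
projections map it finitely onto $Y$. Represent $w$ by a sequence $(w_j)$ in
$W(K)$. For almost all $j$ the pair $(w_j,\sigma^N w_j)$ lies on this locus and
its entries are smooth points of $Y$. Then $F(Y_{w_j}) = Y_{\sigma^N w_j}$.
Conjugating by powers of $\sigma^N$ gives
$F^i(Y_{w_j}) = Y_{\sigma^{Ni} w_j}$ for all $i$. As $w_j$ has finite orbit
under $\sigma$, its germ is periodic under $F$. The $w_j$ are dense in $Y$, so
Lemma~\ref{split} applies. Write $W = W' \oplus W''$ and $w = (w',w'')$
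accordingly.

We claim that $W' = 0$. Since $F = 1$ on $W'$ and $\Sigma^N - 1$ is invertible
on $D_I$, equation~\eqref{equiv} shows that $D_I$ maps to zero in $W'$. So $w'$
is an image of some $z_J$. As $T''$ is tame, (D) gives a constant $y$ with
$\delta(w',y) = \delta(y)$. The kernel of $H_{(w',y)} \to H_y$ then stabilizes
the locus of $w'$, which is minimal. So this kernel is zero, and $w' = g(y)$
for a surjective morphism $g : H_y \to W'$. From $\sigma^N w' = w'$ we get
$g \circ (\Fr_{q^N} - 1) = 0$. Hence $g = 0$, proving the claim.

We may now take $W = H_0$ and the graph $\Gamma$ of $F$ to be defined over $k$.
For almost all $j$ the pairs $(w_j,\sigma^N w_j)$ lie in a single coset of
$\Gamma$. Let $b := w_j - w_{j'}$ for two such indices. Then the periodic
sequence $b, \sigma^N b, \sigma^{2N} b, \ldots$ has all its consecutive pairs
in $\Gamma$. The sequences of period $r$ with this property form a group
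defined over $k$, which is finite because $F^r - 1$ is invertible. So
$b \in H_0(k)$. Thus $w$ is a constant, up to a translation over $K$.

It follows that $Fw = \Fr_{q^N} w$, and so $F = \Fr_{q^N}$. Finally,
$\delta(x_I) = \delta(w)$ by (D), and $(x,w)$ is an image of $x_I$. Therefore
$\delta(x,w) = \delta(w)$.
\end{proof}

\begin{lem}
\label{modular}
Suppose that $(G,\phi)$ has no isotrivial subquotient and that $\delta$
vanishes on all tuples from $T''^*$. Then $\delta(x) = 0$.
\end{lem}

\begin{proof}
If $u(D_I) = 0$, then $w$ is an image of some $z_J$, and
$\delta(x) \leq \delta(x_I) = \delta(w) = 0$.

Suppose that $u(D_I) \neq 0$. Work in the category of objects of $\cA$ equipped
with an automorphism. By~\eqref{equiv} and Lemma~\ref{step},
$(\Sol_I,\Sigma^N)$ has a simple constituent $(E,\Fr_{q^N})$, where $E$ is a
Frobenius stable subgroup of $H_0$ and is thus defined over $\FF_{q^N}$. The
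socle filtration of $(\Sol_I,\Sigma^N)$ is preserved by $\phi$, as are the
isotypic parts of its quotients. One of these parts is isomorphic to
$(E^r,\Fr_{q^N})$ with $r \geq 1$. There $\phi$ commutes with Frobenius, so it
is defined over $\FF_{q^N}$.

A minimal nonzero $\phi$-stable subgroup of $E^r$ over $k$ remains minimal over
$K$, by model completeness. It is a simple constituent of $(G^{nd},\phi)$, and
hence of $(G,\phi)$. This is an isotrivial subquotient, contrary to hypothesis.
\end{proof}

\subsection{Good reduction}
\label{goodred}

In this subsection $\phi$ has good reduction. The constant found in
Lemma~\ref{step} is an image of $x_I$, and we need one which is an image of $x$
itself. The difficulty is illustrated by $y_1 + \theta y_2 \in \Ga(K^*)$, with
$y_1$ and $y_2$ independent constants. We exclude such behaviour by reduction.

Let $v = (\cO,\rho)$ be a place and $\ell \neq p$ a prime. Let $\Lambda$ be the
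pro-$\ell$ Sylow subgroup of the profinite group generated by $\rho$. In a
discrete $\Lambda$-module $B$ killed by a power of $p$, the invariants have a
unique stable complement $eB$, and $e$ is an exact functor. For an algebraic
group $W$ with unipotent part $W_u$, put
$$E(W) := e W_u(\cO), \qquad \overline{E}(W) := e \overline{W}_u(k).$$
\emph{Assertions about these groups are made for almost all $v$ and, given $v$,
for all large $\ell$.} In this sense $E$ and $\overline{E}$ are exact functors
on $\cA$. Indeed, (L) gives surjectivity on $\cO$-points, and $\Lambda$ fixes
any given finite kernel.

The group $\overline{E}(W)$ is Zariski dense in $\overline{W}_u$. For the
quotient by its closure is a connected unipotent group all of whose $k$-points
are fixed by $\Lambda$, and such a group is zero.

We also use the following fact.
\begin{itemize}
\item[(H)] Suppose that an abelian group is a union of finite subgroups stable
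under an automorphism with finitely many fixed points. Then that automorphism
has finitely many fixed points on the quotient by any stable subgroup.
\end{itemize}
This holds because on a finite group the invariants and coinvariants have the
same order, and coinvariants surject onto those of a quotient.

\begin{lem}
\label{unique}
Let $F$ be an automorphism of $Q$ in $\cA$ such that $F^j - 1$ is invertible
for all $j \geq 1$. Then reduction is injective on the $F$-periodic points of
$E(Q)$.
\end{lem}

\begin{proof}
By exactness we may pass to the layers of $Q_u$. So assume that $Q = \Ga^r$ and
$F = \pi_1 \pi_0^{-1}$, with $\pi_0$ and $\pi_1$ as in Lemma~\ref{pencil}. If
the claim fails, then some nonzero $b \in E(Q)$ reduces to zero and is killed
by $a(F)$ for an irreducible $a \in \FF_p[t]$.

Each $a(F)$ is invertible in $\cA$. So for large $\ell$ the polynomial $a$ is
not one of the finitely many exceptions of Lemma~\ref{pencil}. But the points
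$z_i \in E(Q)$ with $\pi_0 z_i = F^i b$ form a nonzero element of $Z_a(\cO)$
which reduces to zero. This contradicts that lemma.
\end{proof}

For a subgroup $B \leq G^n$ put $\cE(B) := e(T^n \cap B_u(K))$. Reduction gives
a bijection $\cE(G^n) \to \overline{E}(G^n)$. On the good primary components
this is Lemma~\ref{equations}. For each of the finitely many other $a$, the
kernel of $a(\phi)$ is finite on the layers of $U$ and, by good reduction, on
those of $\overline{U}$. A power of $\rho$ fixes these kernels, and so acts on
$U[a^\infty]$ and $\overline{U}[a^\infty]$ through a pro-$p$ group. Thus $e$
kills both groups for large $\ell$.

Call $B$ \emph{saturated} if $\cE(B)$ reduces onto $\overline{E}(B)$. The
bijection above commutes with matrices over $\cR$. Hence products of saturated
groups are saturated, and so are their images and preimages in $\cA$ under such
matrices.

\begin{lem}
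\label{saturated}
Suppose that $H_{z'}$ is saturated for every tuple $z'$ from $T''^*$. Then
$H_x$ is saturated, and there is a constant $y$ which is an image of $x$ and
satisfies $\delta(x) = \delta(y)$.
\end{lem}

\begin{proof}
Let $I^-$ be $I$ without its last $d$ elements. Let $B_I \leq (G^n)^I$ be the
preimage in $\cA$ of $H_{z_{I^-}}$ under the map given by $P$ applied to the
shift. Then $B_I$ is saturated and $B_I = H_{x_I} + \Sol_I$. The projections
$B_{I'} \to B_I$ are surjective, because the recurrence can be solved in both
directions.

The dimension of $B_I/H_{x_I}$ is thus nondecreasing in $I$ and bounded. We may
assume that $I$ is long enough for it to be maximal. Then the construction of
$F$ extends to $Q := B_I/S_{x_I}$. Every $F^j - 1$ is invertible on $Q$, since
$F$ is a power of Frobenius on $W$ and $(Q/W,F)$ is a quotient of
$(\Sol_I,\Sigma^N)$.

Let $\mathcal I$ be the image of $\cE(B_I)$ in $E(Q)$. It is stable under $F$,
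since by saturation $\cE(B_{I'})$ projects onto both $\cE(B_I)$ and
$\cE(B_{I+N})$. Any element of $\mathcal I$ is fixed by some power of $\rho$
which commutes with $F$. This power has finitely many fixed points on
$\cE(B_I) \cong \overline{E}(B_I)$, and hence on $\mathcal I$ by (H). So every
element of $\mathcal I$ is $F$-periodic. The $k$-rational points of $E(W)$,
where $W = H_0$, are also $F$-periodic, and they reduce onto $\overline{E}(W)$.

Now let $\xi \in \cE(B_I)$ be a point whose reduction lies in
$\overline{E}(H_{x_I})$. By Lemma~\ref{unique}, its image in $Q$ equals the
$k$-rational point of $W$ with the same reduction. In particular
$\xi \in H_{x_I}$. We conclude that $H_{x_I}$ is saturated and that $u$ maps
$\cE(H_{x_I})$ into $H_0(k)$. The projection $H_x$ of $H_{x_I}$ is then
saturated, as is the kernel $C$ of this projection.

Put $L := u(C) \leq H_0$. The group $u(\cE(C))$ lies in $L$, consists of
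$k$-rational points, and reduces onto $\overline{E}(L)$. So $L$ contains
$\overline{E}(L)$, viewed inside $H_0(k)$, and therefore contains its Zariski
closure $\overline{L}_u$. Comparing dimensions, $L_u = \overline{L}_u$ is
defined over $k$. The semiabelian part of $L$ is defined over $k$ because its
prime-to-$p$ torsion is dense. Hence $L$ is defined over $k$.

Let $y$ be the image of $w$ in $H_0/L$. It is a constant. It is also the image
of $x$ under a morphism $H_x \to H_0/L$ whose kernel is the projection of
$S_{x_I}$. This kernel lies in $S_x$, so $\delta(x) = \delta(y)$ by (D).
\end{proof}

\begin{lem}
\label{lift}
Let $H \leq G$ be saturated. For almost all places, every point of
$\overline{H}(k)$ lifts to a point of $T \cap H(\cO)$.
\end{lem}

\begin{proof}
For a suitable place $v_1$ the group $T_{v_1} \cap H$ contains $\cE(H)$, which
is dense in $H_u$ because its reduction is dense in $\overline{H}_u$. It also
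contains the torsion of the semiabelian part of $H$. So $H$ has a generic point
$x$ in $T_{v_1}^*$. By Lemma~\ref{equations}, $P(\sigma)x = 0$, where $\sigma$
is the automorphism of $v_1$ and $P$ is admissible of some degree $d$.

Put $B := H_{x_{[0,d)}}$, let $\sigma^N$ fix $B$, and put
$\Gamma := H_{x_{[0,N+d)}}$. The points of $\Gamma$ satisfy the recurrence
defined by $P$. The projections to the first and last $d$ coordinates are
isogenies $\pi_0,\pi_1 : \Gamma \to B$. A point of $\Gamma$ is preperiodic for
$\phi$ as soon as one of its two projections is. As $B$ projects onto $H$, it
suffices to prove the lemma for $B$.

Take a place $v = (\cO,\rho)$ at which these data spread out and $\phi$ has
nondegenerate reduction. Let $V \leq \overline{B}(k)$ be the group of
reductions of preperiodic points of $B(\cO)$. By (L), a point
$\gamma \in \overline{\Gamma}(k)$ has $\pi_0 \gamma \in V$ if and only if
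$\pi_1 \gamma \in V$. So $\pi_1 \pi_0^{-1}$ defines an automorphism of
$\overline{B}(k)/V$. It commutes with a power of $\rho$, so by (H) all its
orbits are finite.

Given $b \in \overline{B}(k)$, we can therefore find
$\gamma_1, \ldots, \gamma_r \in \overline{\Gamma}(k)$ with $\pi_0 \gamma_1 = b$
whose image under
$$\Theta : \Gamma^r \to B^r, \qquad
(\gamma_i) \mapsto (\pi_1 \gamma_i - \pi_0 \gamma_{i+1})_{i \in \ZZ/r\ZZ},$$
lies in $V^r$. The points killed by $\Theta$ are periodic solutions of the
recurrence. By good reduction the resultants of $P$ with the $s^j - 1$ remain
isogenies on $\overline{G}$. So $\Theta$ is an isogeny on the special fibre.

By (L), the tuple $(\gamma_i)$ lifts to an $\cO$-point whose image under
$\Theta$ is preperiodic. Applying a suitable $\phi^m - \phi^n$ to this lift
gives a periodic solution of the recurrence, whose terms lie in $T$. Hence the
lift is itself preperiodic, and $b \in V$.
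\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a place $v_1$ as in Lemma~\ref{equations}, with automorphism $\sigma_1$
and polynomial $P_1$. Let $T_2$ be the sum of the finitely many $U[a^\infty]$
for which $a$ is not good at $v_1$. Choose a second such place $v_2$ at which
all these $a$ are good. Then
$$P_2(\sigma_2) T_2 = 0, \qquad P_1(\sigma_1) T \subseteq T_2.$$
The zero group is tame, and it satisfies the hypotheses placed on $T''$ in
Lemmas~\ref{modular} and~\ref{saturated}. We may therefore apply
Lemmas~\ref{step}, \ref{modular} and~\ref{saturated}, each under its hypothesis
on $\phi$, first to $0 \leq T_2$ and then to $T_2 \leq T$. Their conclusions
hold for all tuples from $T^*$.

Suppose that $X \cap T$ is dense in $X$, and let $x \in T^*$ be generic in $X$.
In case (2) we have $\delta(x) = 0$, so $X$ is a coset, and it contains a point
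of $T$.

In general there is a constant $y$ with $\delta(x,y) = \delta(y)$. Translating
$y$ by a $k$-point, we may assume that it lies in $H_0 := H_y$. Put
$H := H_{(x,y)}$. By \L o\'{s}'s theorem the points of $T \times H_0(k)$ are
dense in the locus of $(x,y)$. Let $(a,b)$ be one of them. Let $X' \subseteq H$
be the locus of $(x - a, y - b)$, and $X_0$ that of $y - b$. Since $X'$
generates $H$, the points of $T \times H_0(k)$ are dense in $H$. The
codimension of $X'$ in $H$ equals that of $X_0$ in $H_0$, so $X'$ is a
component of $H \cap (G \times X_0)$. This proves (1). If $\phi$ has good
reduction, we may take $y$ to be an image of $x$. Then $H \to G$ has finite
kernel and $X$ is special.

Conversely, suppose that $\phi$ has good reduction and that $X$ is special,
with data $H_0$, $X_0$, $H$, $X'$ and $a$. Equip $G \times H_0$ with the product
of $\phi$ and a Frobenius endomorphism of $H_0$. This map has good reduction,
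and its group of preperiodic points is $T \times H_0(k)$. As at the start of
the section, up to isogeny we may apply the preceding results to it.

Since $H$ has a dense set of preperiodic points, it is saturated. By
Lemma~\ref{lift}, for almost all places every $k$-point of $\overline{X}'$
lifts to a point of $H \cap (T \times H_0(k))$. Reduction does not change the
second coordinate, so the lift lies in $H \cap (G \times X_0)$. It lies in $X'$
provided that the given point avoids the reductions of the other components.
Thus $T \times H_0(k)$ is dense in $X'$, and $T$ is dense in $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tmod}]
The maps $\phi$ and $\phi^n - 1$ are \'{e}tale on $G$ and on all its
$\phi$-stable subquotients. In particular $\phi$ is nondegenerate. Suppose that
there is an isotrivial subquotient, and apply Lemma~\ref{slopes} over $k$ to its
model. Since $\phi$ is \'{e}tale, its positive and negative powers are bounded
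on the Cartier module, so only $\cG_0$ occurs. A power of $\phi$ is then an
automorphism of a formal group over $k$, and a further power $\phi^n$ is tangent
to the identity. Hence $\phi^n - 1$ is inseparable. This is a contradiction, as
the inseparable degree is invariant under isogeny. Now apply
Theorem~\ref{main}(2) to each component of the closure.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BNS} G. Binyamini, D. Novikov and F. M. Saettone, The Pila-Zannier
strategy for Drinfeld modules and Drinfeld modular curves, arXiv:2607.19952.

\bibitem{Br} M. Brion, Commutative algebraic groups up to isogeny,
\emph{Doc. Math.} {\bf 22} (2017).

\bibitem{Ch} Z. Chatzidakis, A note on canonical bases and one-based types in
supersimple theories, \emph{Confluentes Math.} {\bf 4} (2012).

\bibitem{Dem} L. Demangos, Some examples toward a Manin-Mumford conjecture for
abelian uniformizable $T$-modules, \emph{Ann. Fac. Sci. Toulouse Math.} (6)
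{\bf 25} (2016), 171--190.

\bibitem{De} L. Denis, G\'{e}om\'{e}trie diophantienne sur les modules de
Drinfeld, in \emph{The arithmetic of function fields}, de Gruyter, 1992,
285--302.

\bibitem{HrML} E. Hrushovski, The Mordell-Lang conjecture for function fields,
\emph{J. Amer. Math. Soc.} {\bf 9} (1996), 667--690.

\bibitem{HrMM} E. Hrushovski, The Manin-Mumford conjecture and the model theory
of difference fields, \emph{Ann. Pure Appl. Logic} {\bf 112} (2001), 43--115.

\bibitem{MMA} \emph{Manin-Mumford for Anderson modules}, preprint,
arXiv:2612.42891.

\bibitem{PZ} A. Pillay and M. Ziegler, Jet spaces of varieties over
differential and difference fields, \emph{Selecta Math.} {\bf 9} (2003),
579--599.

\bibitem{PR} R. Pink and D. Roessler, On $\psi$-invariant subvarieties of
semiabelian varieties and the Manin-Mumford conjecture,
\emph{J. Algebraic Geom.} {\bf 13} (2004), 771--798.

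\bibitem{ScDr} T. Scanlon, Diophantine geometry of the torsion of a Drinfeld
module, \emph{J. Number Theory} {\bf 97} (2002), 10--25.

\bibitem{ScMM} T. Scanlon, A positive characteristic Manin-Mumford theorem,
\emph{Compos. Math.} {\bf 141} (2005), 1351--1364; preprint version, March 2003.

\bibitem{Zi} T. Zink, \emph{Cartiertheorie kommutativer formaler Gruppen},
Teubner, Leipzig, 1984.

\end{thebibliography}

\end{document}
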